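# Dispersion and the Cauchy problem for the singular generalized SQG equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the generalized surface quasi-geostrophic equation in the singular range, where the velocity is $\alpha\in(0,1)$ derivatives rougher than the transported scalar. The Cauchy problem is known to be well-posed in $H^s$ for $s>2+\alpha$, when the velocity is Lipschitz, and ill-posed just below this index. We prove that only the critical points of the scalar are responsible for this threshold. Away from them the problem is well-posed for $s>2+\alpha/2$, for large data with non-Lipschitz velocity. The index $2+\alpha/2$ is optimal near every smooth solution.

The gain comes from a dispersive term of order $\alpha$ generated by the gradient of the scalar. We exploit it through bilinear estimates, deduced from conservation laws for frequency-localized energy densities.

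## 1. Introduction

This paper deals with a family of active scalar equations in the plane. We ask how rough the scalar may be if its evolution is to remain determined and stable.

Fix $0<\alpha<1$ and $e\in\mathbf R^2$. The scalar is $\Theta=e\cdot x+\theta(t,x)$, and the equation is
$$
\partial_t\theta+u\cdot(e+\nabla\theta)=0,\qquad u=U\theta:=\nabla^\perp|D|^{\alpha-1}\theta, \tag{1.1}
$$
where $D=-i\nabla$ and $\nabla^\perp=(-\partial_2,\partial_1)$. For $e=0$ this is the generalized SQG equation with singular velocity of Chae, Constantin, Córdoba, Gancedo and Wu [5], whose parameter is $\beta=1+\alpha$. For $e\ne0$ it is the same equation with an ambient gradient, as in Sukhatme–Smith [18]. We write $g=e+\nabla\theta$.

The known Sobolev well-posedness results for (1.1) require $s>2+\alpha$, and norm inflation occurs below this index (see Section 1.2). Our goal is to show that the true threshold is a local quantity, and to compute it. Here is a first statement; complete ones are in Section 1.3.

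**Theorem.** *Let $\theta_0\in H^\infty(\mathbf R^2)$ and $x_0\in\mathbf R^2$. Set*
$$
s(x_0)=\begin{cases}2+\alpha/2&\text{if } e+\nabla\theta_0(x_0)\neq0,\\ 2+\alpha&\text{if } e+\nabla\theta_0(x_0)=0.\end{cases}
$$
*Consider perturbations of $\theta_0$ which are small in $H^s$ and supported close to $x_0$. If $s>s(x_0)$, they give rise to solutions, unique in a suitable class and uniformly bounded in $H^s$ on a common time interval. If $1+\alpha<s<s(x_0)$, they can make the $H^s$ norm arbitrarily large in an arbitrarily short time.*

**Remark 1.1.**

- For $s$ close to $2+\alpha/2$, the initial velocity is in general only Hölder continuous, with exponent close to $1-\alpha/2$.
- The positive statement at a critical point is classical. The new content is the index $2+\alpha/2$, in both directions, and the fact that norm inflation occurs near every smooth solution.
- We do not decide the endpoint $s=s(x_0)$.

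The proof of well-posedness has three steps. We first show that the energy density of each frequency-localized piece of a solution obeys a continuity equation, whose velocity is $u$ plus a group velocity. We then prove that two such densities overlap only briefly when their group velocities differ. Finally we use this to control the cubic terms in the energy estimates.

Three features of the argument should be pointed out.

- We never estimate $\nabla u$ in $L^1_tL^\infty_x$, and we construct no parametrix for the rough equation.
- We use no curvature of the dispersion relation, whose Hessian degenerates along two lines. We only use that three interacting waves never share the same group velocity.
- The bilinear estimates hold for arbitrary weak solutions in the class considered. When there are no critical points, this gives unconditional uniqueness.

### 1.1. Assumptions on the initial data

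Fix $\zeta,\zeta_1\in C^\infty_b(\mathbf R^2;[0,1])$ and put $\Omega=\{\zeta=1\}$. We assume that $\zeta_1=1$ on $\Omega$ and that $\zeta_1=0$ where $\zeta\le1/2$. Set
$$
\|f\|_{s,\zeta}=\|f\|_{H^s}+\|\zeta f\|_{H^{s+\alpha/2}}.
$$
Given $s>2$ and $M_0,c_0>0$, let $\mathcal D$ be the set of functions $\theta_0$ such that

- **(H1)** $\|\theta_0\|_{s,\zeta}\le M_0$;
- **(H2)** $|e+\nabla\theta_0|\ge c_0$ outside $\Omega$.

**Examples.**

1. If $e\ne0$ and $\zeta=\zeta_1=0$, we obtain all $\theta_0\in H^s$ such that $e+\nabla\theta_0$ does not vanish. These form an open subset of $H^s$ containing $0$.
2. If $e=0$, one may take for $1-\zeta$ any cut-off compactly supported in $\{\nabla\theta_0\neq0\}$.

### 1.2. Regularity thresholds

For $e=0$ the equation is invariant under $\theta\mapsto\lambda^{-1-\alpha}\theta(t,\lambda x)$. This singles out $H^{2+\alpha}$, which is usually called the critical space.

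Local well-posedness was proved in $H^4$ in [5], and in $H^s$, $s>2+\alpha$, by Hu, Kukavica and Ziane [11]. Rusin and Wang [17] reached the Besov space $B^{2+\alpha}_{2,1}$. Jolly, Kumar and Martinez [14] reached $H^{2+\alpha}$ for logarithmically regularized velocities. We refer to Kumar [15] for a recent account.

In the opposite direction, Córdoba, Lucas-Manchón and Martínez-Zoroa [8] proved norm inflation near $\theta=0$, and non-existence, for $3/2+\alpha<s<2+\alpha$. Ill-posedness in Hölder spaces is proved in [9]. For still more singular velocities, Chae, Jeong and Oh [6] obtained ill-posedness from the degeneracy of dispersion at critical points. Rough fronts, which obey a one-dimensional dispersive equation, were studied by Ai and Avadanei [1].

The only scaling which preserves the size of $g$ is $\theta\mapsto\lambda^{-1}\theta(\lambda^\alpha t,\lambda x)$, and it singles out $H^2$. The index $2+\alpha/2$ lies halfway between the two scaling indices.

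### 1.3. Main results

**Theorem 1.2.** *Let $s>2+\alpha/2$ and $M_0,c_0>0$. There exist $T,C>0$ such that, for each $\theta_0\in\mathcal D$, equation (1.1) has a solution $\theta\in C^0([0,T];H^s)$ with initial value $\theta_0$ and $\sup_t\|\theta(t)\|_{s,\zeta_1}\le C$. Moreover:*

1. *it is the only solution such that $\sup_t\|\theta(t)\|_{s,\zeta_1}<\infty$;*
2. *the map $\theta_0\mapsto\theta$ is continuous from $\mathcal D$, with the $H^s$ topology, to $C^0([0,T];H^s)$;*
3. *if $\theta_0\in H^\infty$, then $\theta\in C^\infty([0,T];H^\infty)$.*

In Example 1, uniqueness thus holds in the whole of $L^\infty([0,T];H^s)$.

**Theorem 1.3.** *Let $\theta_0\in H^\infty$, $x_0\in\mathbf R^2$ and $1+\alpha<s<s(x_0)$. For every $\varepsilon>0$ there exist $t_1\in(0,\varepsilon]$ and $p_0\in C_0^\infty(B(x_0,\varepsilon))$ with*
$$
\|p_0\|_{H^s}+\|p_0\|_{W^{1,\infty}}\le\varepsilon,
$$
*such that the smooth solution $\theta$ with initial value $\theta_0+p_0$ exists on $[0,t_1]$ and satisfies $\|\theta(t_1)\|_{H^s}\ge1/\varepsilon$.*

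The first theorem follows from these two. At a regular point, take $\zeta=0$ near $x_0$ and $\zeta=1$ outside a slightly larger ball. At a critical point, take $\zeta=1$ and replace $s$ by $s-\alpha/2$.

### 1.4. Paradifferential reduction

In the notation of Bony [3], the principal part of (1.1) is
$$
\partial_t\theta+T_u\cdot\nabla\theta+iT_{g\cdot m}\theta,\qquad m(\xi)=\xi^\perp|\xi|^{\alpha-1}.
$$
This is a rough transport operator followed by a dispersive operator of order $\alpha<1$. A reduction of this form, and the use of its subprincipal term to pass the Lipschitz threshold, appear in the work of Alazard, Burq and Zuily [2] on gravity water waves, where the gain comes from Strichartz estimates.

Here the group velocity relative to the fluid is
$$
V(g,\xi)=\nabla_\xi\big(g\cdot m(\xi)\big)=-|\xi|^{\alpha-1}\Big(I-(1-\alpha)\frac{\xi\otimes\xi}{|\xi|^2}\Big)g^\perp. \tag{1.2}
$$
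It is even in $\xi$ and satisfies
$$
\alpha|g||\xi|^{\alpha-1}\le|V(g,\xi)|\le|g||\xi|^{\alpha-1}. \tag{1.3}
$$

### 1.5. Bilinear estimates

We end this introduction with a heuristic account of the proofs.

**Linearized equation.** Take $u=0$ and $g=e\neq0$. A wave $f_\mu$ of frequency $\mu$ crosses its own wavelength in time $\mu^{-\alpha}$, while a wave $f_\lambda$ with $\lambda\gg\mu$ hardly moves. One therefore expects
$$
\|f_\mu f_\lambda\|_{L^2_{t,x}}\lesssim\mu^{1-\alpha/2}\|f_\mu(0)\|_{L^2}\|f_\lambda(0)\|_{L^2},
$$
which gains $\alpha/2$ derivatives over Bernstein's inequality.

Conversely, a layer of width $\mu^{-1}$ and length $\mu^{\alpha-1}$, lying along a level line of $\Theta$, stays in place for a unit time. It shears the fluid at unit rate while its $H^s$ norm is $\mu^{s-2-\alpha/2}$.

**The nonlinear equation.** We prove the bilinear estimate with an interaction Morawetz functional. This method is due to Colliander, Keel, Staffilani, Takaoka and Tao [7] and Planchon and Vega [16]. Its use for quasilinear flows, through density-flux identities, is due to Ifrim and Tataru [12, 13].

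The difficulty here is that $u$ is much larger than the group velocities and is not Lipschitz. We choose a weight for which $u$ enters only through difference quotients, as in the commutator lemma of DiPerna and Lions [10]. These quotients are then controlled by the bilinear estimate itself.

For Theorem 1.3 we first create a large deformation of the flow and then add a wave of much higher frequency. This two-step scheme is that of Bourgain and Li [4]; see also [8].

## 2. Tame estimates for the energy densities

In this section $C_0$ denotes constants depending only on $\alpha$. The constants implicit in $\lesssim$ may also depend on $e$ and on the parameter $\delta$ below. Solutions are real-valued distributional solutions in $L^\infty([0,T];H^2)$. They are therefore Lipschitz in time with values in $L^2$.

### 2.1. Frequency localization

Let $0<\delta\le1/8$. We refine a radial Littlewood–Paley decomposition into a smooth partition of unity $1=\sum_Q\varphi_Q$, with $0\le\varphi_Q\in C_0^\infty(Q)$, indexed by the following balls.

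- The ball $Q_0=B(0,2)$, to which we assign the frequency $1$.
- For each dyadic $\lambda\ge2$, finitely many balls $Q=B(\xi_Q,\delta\lambda)$ with $\lambda/2\le|\xi_Q|\le2\lambda$, to which we assign the frequency $\lambda$. These balls and their cut-offs are dilates of those of frequency $2$.

Unless otherwise stated, $\lambda$ is the frequency of $Q$ and $\lambda_j$ is that of $Q_j$. Fix a dyadic number $K\ge64$ with $(K/4)^{\alpha-1}\le\alpha/2$, and set
$$
f_Q=\varphi_Q(D)f,\qquad f_{\ll\lambda}=\sum_{\lambda_1\le\lambda/K}f_{Q_1}.
$$
Note that $f_{\ll\lambda}$ is real when $f$ is.

Let $w$ be the multiple of $\langle x\rangle^{-2-\alpha}$ with integral $1$, and let $w_\lambda(x)=(\delta\lambda)^2w(\delta\lambda x)$. Then
$$
w_\lambda*w_\lambda\le C_0w_\lambda,\qquad |x||\nabla w_\lambda|\le3w_\lambda,\qquad w_\lambda(x+z)\le C_0\langle\lambda z\rangle^3w_\lambda(x). \tag{2.1}
$$
We define
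$$
f_Q^*=\big(w_\lambda*|f_Q|^2\big)^{1/2},\qquad G_\lambda[f]=\sum_{\lambda_1\le\lambda/K}\lambda_1^{1+\alpha}f^*_{Q_1}.
$$

**Lemma 2.1.** *We have $\|f_Q^*\|_{L^2}=\|f_Q\|_{L^2}$ and $\|f^*_Q\|_{L^\infty}\le\|f_Q\|_{L^\infty}\lesssim\lambda\|f_Q\|_{L^2}$. Moreover, for $k\le2$,*
$$
f_Q^*(x+z)\lesssim\langle\lambda z\rangle^2f_Q^*(x),\qquad|\nabla^kf_Q|+\lambda^{-\alpha}|\nabla^kUf_Q|\lesssim\lambda^kf_Q^*. \tag{2.2}
$$
*If $b$ is either $Uf_{\ll\lambda}$ or $\lambda^{\alpha-1}\nabla f_{\ll\lambda}$, then*
$$
|\nabla b|\lesssim G_\lambda[f],\qquad|b(x)-b(y)|\lesssim|x-y|\big(G_\lambda[f](x)+G_\lambda[f](y)\big). \tag{2.3}
$$

*Proof.* The norm bounds are clear, and the first inequality in (2.2) follows from (2.1). The functions in the second inequality are convolutions of $f_Q$ with kernels of size $O(\lambda^kw_\lambda)$. This includes the case $Q=Q_0$, because the kernel of $U$ decays like $|x|^{-2-\alpha}$. We conclude by $w_\lambda*|f_Q|\le f_Q^*$.

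To prove (2.3), treat each $Q_1$ separately by (2.2). Use the mean value theorem if $\lambda_1|x-y|\le1$ and the triangle inequality otherwise. ∎

**Definition 2.2.** *A triple $(Q_1,Q_2,Q_3)$ is* interacting *if $Q_3$ meets $Q_1+Q_2$, or if $Q_3$ meets $Q_2$ and $\lambda_1\le\lambda_3/K$.*

In an interacting triple the two largest frequencies are comparable, and $\lambda_1\le\lambda_3/K$ implies $\lambda_1\le\lambda_2$. We set
$$
S_Q[\theta,f]=(f_Q^*)^2+\sum_{(Q_1,Q_2,Q)\text{ interacting}}\lambda_1^{1+\alpha}\,\theta^*_{Q_1}f^*_{Q_2}f^*_Q .
$$
We write $S_Q[\theta]$ for the same expression with $f=\theta$ and with the sum restricted to $\lambda_1\le\lambda_2$. In this restricted sum $\lambda_2\gtrsim\lambda$. Both expressions dominate $G_\lambda[\theta](f_Q^*)^2$.

### 2.2. A conservation law

**Proposition 2.3.** *Consider one of the following two situations.*

*(A) The real functions $f,\theta',\theta''\in L^\infty([0,T];H^2)$ satisfy*
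$$
\partial_tf+U\theta'\cdot\nabla f+(e+\nabla\theta'')\cdot Uf=0,
$$
*and $S_Q=S_Q[\theta',f]+S_Q[\theta'',f]$.*

*(B) The function $f=\theta'=\theta''=\theta$ solves (1.1), and $S_Q=S_Q[\theta]$.*

*Set $\tilde u=U\theta'_{\ll\lambda}$ and $\tilde g=e+\nabla\theta''_{\ll\lambda}$. Then $\rho=(f_Q^*)^2$ satisfies*
$$
\partial_t\rho+\operatorname{div}(\rho v)=R,\qquad|R|\lesssim S_Q+w_\lambda*S_Q, \tag{2.4}
$$
*where $v=0$ if $Q=Q_0$, and otherwise*
$$
|v-\tilde u-V(\tilde g,\xi_Q)|\le C_0\,\delta\,|\tilde g|\,\lambda^{\alpha-1}. \tag{2.5}
$$

*Proof.* **Step 1: paralinearization.** Put $h=f_Q$ and $F=\partial_th+\tilde u\cdot\nabla h+\tilde g\cdot Uh$. We claim that
$$
|hF|\lesssim w_\lambda*S_Q. \tag{2.6}
$$
In case (A), with sums over pairs $(Q_1,Q_2)$,
$$
\begin{aligned}
-F={}&\sum_{\lambda_1\le\lambda/K}\Big([\varphi_Q(D),U\theta'_{Q_1}]\cdot\nabla f_{Q_2}+[\varphi_Q(D),\nabla\theta''_{Q_1}]\cdot Uf_{Q_2}\Big)\\
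&+\sum_{\lambda_1>\lambda/K}\varphi_Q(D)\Big(U\theta'_{Q_1}\cdot\nabla f_{Q_2}+\nabla\theta''_{Q_1}\cdot Uf_{Q_2}\Big).
\end{aligned}
$$
Only interacting triples contribute. By (2.2), each term is bounded by a multiple of
$$
\lambda_1^{1+\alpha}\int\lambda^2\langle\lambda(x-y)\rangle^{-10}\,\theta^*_{Q_1}(y)f^*_{Q_2}(y)\,dy, \tag{2.7}
$$
with $\theta=\theta'$ or $\theta''$. Indeed, in the first sum $\lambda_2\simeq\lambda$, and the mean value theorem applied in the kernel of the commutators gives the factors $\lambda_1^{1+\alpha}\lambda_2/\lambda$ and $\lambda_1^2\lambda_2^\alpha/\lambda$. In the second sum $\lambda_2\lesssim\lambda_1$, and the factors are $\lambda_1^\alpha\lambda_2$ and $\lambda_1\lambda_2^\alpha$.

In case (B) we have $\varphi_Q(D)(U\theta_{\ll\lambda}\cdot\nabla\theta_{\ll\lambda})=0$. Hence $-F$ is the first sum above plus
$$
\sum_{\lambda_1,\lambda_2>\lambda/K}\varphi_Q(D)\big(U\theta_{Q_1}\cdot\nabla\theta_{Q_2}\big).
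$$
Here $\lambda_1\simeq\lambda_2$, so (2.7) holds after relabelling the balls to have $\lambda_1\le\lambda_2$.

Since $|h(x)|\lesssim\langle\lambda(x-y)\rangle^2f_Q^*(y)$, the claim (2.6) follows in both cases.

**Step 2: the flux.** We have
$$
\partial_t|h|^2+\operatorname{div}(\tilde u|h|^2)+2\sum_k\tilde g_k\operatorname{Re}(\bar hU_kh)=2\operatorname{Re}(\bar hF).
$$
If $Q=Q_0$, then $\tilde u=0$ and $\tilde g=e$. The third term is $O(\rho)$, and it suffices to convolve with $w_1$.

Otherwise $2\operatorname{Re}(\bar hU_kh)=\operatorname{div}J_k$, where $J_k$ is the real vector field
$$
J_k=(2\pi)^{-4}\iint e^{ix\cdot(\xi-\eta)}\Big(\int_0^1\nabla m_k(\eta+\tau(\xi-\eta))\,d\tau\Big)\hat h(\xi)\overline{\hat h(\eta)}\,d\xi\,d\eta.
$$
Subtract $\nabla m_k(\xi_Q)$ from the symbol and cut it off to $B(\xi_Q,2\delta\lambda)^2$. The derivatives of order $j$ of the result are $O(\delta\lambda^{\alpha-1}(\delta\lambda)^{-j})$, uniformly in $\delta$. Its kernel is thus bounded by $C_0\delta\lambda^{\alpha-1}w_\lambda\otimes w_\lambda$, and
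$$
\big|J_k-\nabla m_k(\xi_Q)|h|^2\big|\le C_0\delta\lambda^{\alpha-1}\rho. \tag{2.8}
$$

Define $v$ by $\rho v=\rho\tilde u+\sum_k\tilde g_k\,w_\lambda*J_k$, and by $v=\tilde u+V(\tilde g,\xi_Q)$ where $\rho=0$. Then (2.5) follows from (2.8) and (2.1). A direct computation gives, with summation over $k$,
$$
\begin{aligned}
R={}&2w_\lambda*\operatorname{Re}(\bar hF)+w_\lambda*(\nabla\tilde g_k\cdot J_k)+\nabla\tilde g_k\cdot(w_\lambda*J_k)\\
&+\int\nabla w_\lambda(x-y)\cdot\Big[(\tilde u(x)-\tilde u(y))|h(y)|^2+(\tilde g_k(x)-\tilde g_k(y))J_k(y)\Big]dy.
\end{aligned}
$$
The first term is handled by (2.6). By (2.1), (2.3) and $|J_k|\lesssim\lambda^{\alpha-1}\rho$, the others are $O(G\rho+w_\lambda*(G\rho))$, where $G=G_\lambda[\theta']+G_\lambda[\theta'']$. ∎

### 2.3. Sobolev estimates for smooth solutions

Let $\|\cdot\|_B$ be the norm of $B^{1+\alpha}_{\infty,1}$. It controls $\|\nabla U\theta\|_{L^\infty}$, and it is controlled by the $H^\sigma$ norm when $\sigma>2+\alpha$. The *residual* of a function $\theta^a$ is $\partial_t\theta^a+U\theta^a\cdot(e+\nabla\theta^a)$. We record the classical theory in the form we need.

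**Corollary 2.4.** *Each $\theta_0\in H^\infty$ has a unique maximal smooth solution, which continues as long as $\int\|\theta\|_B\,dt$ is finite. For $\sigma>0$,*
$$
\|\theta(t)\|_{H^\sigma}\le C_\sigma\|\theta_0\|_{H^\sigma}\exp\Big(C_\sigma\int_0^t(1+\|\theta\|_B)\Big). \tag{2.9}
$$
*If $\theta^a\in C^1([0,t];H^\infty)$ has residual $r$ and $\theta^a(0)=\theta_0$, then*
$$
\|(\theta-\theta^a)(t)\|_{L^2}\le\exp\Big(C_0\int_0^t\|\theta^a\|_B\Big)\int_0^t\|r\|_{L^2}. \tag{2.10}
$$

*Proof.* Integrating (2.4) in $x$ gives
$$
\frac d{dt}\|\theta_Q\|_{L^2}^2\lesssim(1+\|\theta\|_B)\|\theta_Q\|_{L^2}\sum_{\lambda_2\gtrsim\lambda}\|\theta_{Q_2}\|_{L^2}.
$$
Schur's test and Gronwall's lemma yield (2.9).

The difference $d=\theta-\theta^a$ solves $\partial_td+u\cdot\nabla d+(e+\nabla\theta^a)\cdot Ud=-r$. The kernel of $U$ is odd and of size $|z|^{-2-\alpha}$, so
$$
|\langle d,\nabla\theta^a\cdot Ud\rangle|\le C_0\|d\|_{L^2}^2\int\frac{\|\nabla\theta^a(\cdot+z)-\nabla\theta^a\|_{L^\infty}}{|z|^{2+\alpha}}\,dz\le C_0\|\theta^a\|_B\|d\|_{L^2}^2.
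$$
This proves (2.10), and uniqueness.

For $e=0$, local existence in $H^k$, $k\ge4$, is [5, Theorem 1.1]. For any $e$ it follows from the usual Friedrichs scheme. Indeed, the first inequality of this proof is a fixed-time bound on the nonlinearity, so it also holds for the equation truncated by $\mathbf 1_{|D|\le n}$. The continuation criterion follows from (2.9). ∎

## 3. Bilinear estimates

### 3.1. Assumptions and statement

Fix $s>2+\alpha/2$ and $\nu\in(0,1/2]$ such that $2+\alpha/2+2\nu\le s$. Let $0<c\le1$. The parameter $\delta$ will be chosen in terms of $\alpha,\nu,c$ only.

Let $M\ge1$, and let $g_*=g_*(x)$ be a smooth vector field such that
$$
|g_*|\le1/c\ \text{ and }\ |\nabla g_*|\le M\ \text{ on }\mathbf R^2,\qquad|g_*|\ge c\ \text{ outside }\Omega.
$$

**Assumption 3.1.** *The function $\theta$ solves (1.1) on $[0,T]$, with $T\le1$, and at each time:*

*(a) $\|\theta\|_{H^s}\le M$;*

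*(b) $\theta_Q^*\le M\lambda^{1-s-\alpha/2}$ on $\Omega$, for all $Q$;*

*(c) $|e+\nabla\theta-g_*|\le\delta$ on $\mathbf R^2$.*

In Sections 3 and 4, implicit constants may also depend on $s,c,M,\zeta$, but never on $T$. We write $L^1$ for $L^1([0,T]\times\mathbf R^2)$.

Since $s>2$, there is $\lambda_0\ge2M/\delta$, with $\lambda_0\lesssim1$, such that
$$
\|u-u_{\ll\lambda}\|_{L^\infty}\le\delta\lambda^{\alpha-1},\qquad\|\nabla\theta-\nabla\theta_{\ll\lambda}\|_{L^\infty}\le\delta\qquad(\lambda\ge\lambda_0). \tag{3.1}
$$
Suppose that $\theta'=\theta$ and $\theta''$ both satisfy Assumption 3.1. Then (2.5) implies
$$
|v-u-V(g_*,\xi_Q)|\le C_1\delta\lambda^{\alpha-1}\qquad\text{if }\lambda\ge\lambda_0, \tag{3.2}
$$
where $C_1$ depends only on $\alpha$ and $c$.

**Definition 3.2.** *A* density at $Q$ carried by $\theta$ *is a function $\rho\ge0$, Lipschitz in time with values in $L^1(\mathbf R^2)$, together with a pair $(v,R)$, such that*
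$$
\partial_t\rho+\operatorname{div}(\rho v)=R,\qquad|v|\lesssim1,\qquad\rho(t,x)\lesssim\rho(t,y)\ \text{ for }|x-y|\le1/\lambda,
$$
*and (3.2) holds. We set*
$$
[\rho]^2=\|\rho\|_{L^\infty_tL^1_x}+\|R\|_{L^1}+\|G_\lambda[\theta]\rho\|_{L^1}.
$$

Proposition 2.3 provides such densities; in particular $(\theta_Q^*)^2$ is one. The purpose of this section is the following estimate.

**Theorem 3.3.** *If $\delta$ is small enough, depending on $\alpha,\nu,c$, there is $T_0\gtrsim1$ with the following property. Let $\theta$ satisfy Assumption 3.1 with $T\le T_0$. Let $(Q_1,Q_2,Q_3)$ be interacting, and let $\rho_2,\rho_3$ be densities at $Q_2,Q_3$ carried by $\theta$. Then*
$$
\lambda_1^{1+\alpha}\big\|\theta^*_{Q_1}\sqrt{\rho_2\rho_3}\big\|_{L^1}\lesssim T^{1/2}\lambda_1^{-\nu}[\rho_2][\rho_3].
$$

### 3.2. Transversality

**Lemma 3.4.** *There is $c_1=c_1(\alpha,c)>0$ such that the following holds for $\delta$ small depending on $\alpha$. Let $(Q_1,Q_2,Q_3)$ be interacting, with smallest frequency $\lambda_i\ge2$. For every $x\notin\Omega$ there is $j\ne i$ with*
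$$
|V(g_*(x),\xi_{Q_i})-V(g_*(x),\xi_{Q_j})|\ge c_1\lambda_i^{\alpha-1}.
$$

*Proof.* If $|\xi'|\ge(K/4)|\xi|$, then (1.3) and the choice of $K$ give
$$
|V(g,\xi)-V(g,\xi')|\ge\tfrac\alpha2|g||\xi|^{\alpha-1}. \tag{3.3}
$$
This settles the second case of Definition 2.2.

In the first case, pick $\xi_j\in Q_j$ with $\xi_3=\xi_1+\xi_2$. We claim that
$$
\max_{j,k}|V(g,\xi_j)-V(g,\xi_k)|\ge C_0^{-1}|g|\big(\min_j|\xi_j|\big)^{\alpha-1}. \tag{3.4}
$$
By homogeneity, (3.3) and compactness, it suffices to show that for $g\neq0$ the three velocities cannot have a common value $V_0$.

Suppose they do. By (1.2), each $\xi_j$ is a zero of the quadratic form
$$
\xi\mapsto V_0^\perp\cdot\big(|\xi|^2g^\perp-(1-\alpha)(\xi\cdot g^\perp)\xi\big).
$$
This form is not identically zero, since $V_0\ne0$ and a nonzero product of two real linear forms is not a multiple of $|\xi|^2$. Its zeros therefore lie on at most two lines through the origin.

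So two of the $\xi_j$ are collinear, and hence all three are. On a line through the origin $|V|$ determines $|\xi|$, so they have the same length. This contradicts $\xi_3=\xi_1+\xi_2$ and proves (3.4).

Replacing $\xi_j$ by $\xi_{Q_j}$ changes $V$ by at most $C_0\delta|g|\lambda_i^{\alpha-1}$. The triangle inequality completes the proof. ∎

From now on $\delta\le c$ is fixed so that Lemma 3.4 holds and $(2C_1+4)\delta\le\nu c_1/4$.

### 3.3. The interaction inequality

**Proposition 3.5.** *Let $\rho,\rho'$ be densities carried by $\theta$, at balls $Q,Q'$ of frequencies $\mu$ and $\lambda$, where $\lambda_0\le\mu\le\lambda$. Set*
$$
b(x)=\mu^{1-\alpha}\big(V(g_*(x),\xi_Q)-V(g_*(x),\xi_{Q'})\big),\qquad E=\{|b|\ge c_1\}.
$$
*Then*
$$
\int_0^T\!\!\int_E\rho\rho'\,dx\,dt\lesssim\mu^{2-\alpha+\nu}[\rho]^2[\rho']^2.
$$

*Proof.* Let $\psi(z)=z\langle z\rangle^{\nu-1}$. Its Jacobian matrix is symmetric and satisfies
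$$
\nu\langle z\rangle^{\nu-1}I\le\psi'(z)\le\langle z\rangle^{\nu-1}I. \tag{3.5}
$$
Take a smooth $\chi_0:\mathbf R^2\to[0,1]$, equal to $1$ on $B(0,1/2)$ and vanishing outside $B(0,1)$. Put
$$
n(y)=\big(1-\chi_0(b(y)/c_1)\big)b(y),\qquad\Phi(x,y)=\chi_0\Big(\frac{M(x-y)}\delta\Big)\,n(y)\cdot\psi(\mu(x-y)),
$$
and
$$
I(t)=\iint\Phi(x,y)\rho(t,x)\rho'(t,y)\,dx\,dy.
$$
The continuity equations give
$$
\frac{dI}{dt}=\iint\big(v(x)\cdot\nabla_x+v'(y)\cdot\nabla_y\big)\Phi\;\rho(x)\rho'(y)+\iint\Phi\,\big(R(x)\rho'(y)+\rho(x)R'(y)\big).
$$

Call a quantity *acceptable* if it is $O(\mu^\nu[\rho]^2[\rho']^2)$. Since $|\Phi|\lesssim\mu^\nu$, the values of $I$ and the time integral of the last term are acceptable. So are the contributions in which a derivative falls on the cut-off or on $n$.

There remains the integral of $\rho(x)\rho'(y)$ against
$$
\mu\,\chi_0\Big(\frac{M(x-y)}\delta\Big)\,n(y)\cdot\psi'(z)\big(v(x)-v'(y)\big),\qquad z=\mu(x-y).
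$$
On the support of the cut-off, $|g_*(x)-g_*(y)|\le\delta$. Hence, by (3.1) and (3.2),
$$
v(x)-v'(y)=u_{\ll\mu}(x)-u_{\ll\mu}(y)+\mu^{\alpha-1}\big(b(y)+b'\big),\qquad|b'|\le(2C_1+4)\delta\le\frac{\nu c_1}4.
$$

By (2.3) and (3.5),
$$
\mu|\psi'(z)|\,|u_{\ll\mu}(x)-u_{\ll\mu}(y)|\lesssim\langle z\rangle^\nu\big(G_\mu[\theta](x)+G_\mu[\theta](y)\big).
$$
As $\langle z\rangle\lesssim\mu$ and $G_\mu\le G_\lambda$, this contribution is acceptable.

The last part has a sign. Indeed $|b|\ge c_1/2$ where $n\neq0$, so (3.5) gives
$$
n\cdot\psi'(z)(b+b')\ge\frac\nu2|n||b|\langle z\rangle^{\nu-1}.
$$
Keeping only $y\in E$ and $|x-y|\le1/\mu$, we obtain
$$
\mu^\alpha\int_0^T\!\!\int_E\rho'(y)\int_{|x-y|\le1/\mu}\rho(x)\,dx\,dy\,dt\lesssim\mu^\nu[\rho]^2[\rho']^2.
$$
The inner integral is $\gtrsim\mu^{-2}\rho(y)$, which completes the proof. ∎

### 3.4. Proof of Theorem 3.3

Set $y_Q=\lambda^s[(\theta_Q^*)^2]$, $\rho_1=(\theta^*_{Q_1})^2$ and $a_j=\|\rho_j\|_{L^\infty_tL^1_x}^{1/2}\le[\rho_j]$.

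**Step 1: a preliminary estimate.** We claim that
$$
\lambda_1^{1+\alpha}\big\|\sqrt{\rho_1\rho_2\rho_3}\big\|_{L^1}\lesssim T^{1/2}\lambda_1^{-\nu}\Big(y_{Q_1}[\rho_2]a_3+y_{Q_1}a_2[\rho_3]+[\rho_2][\rho_3]\Big). \tag{3.6}
$$
By Assumption 3.1(b), the contribution of $\Omega$ is $O(T\lambda_1^{2+\alpha/2-s}a_2a_3)$.

Let $\lambda_i$ be the smallest frequency. If $\lambda_i\ge\lambda_0$, Lemma 3.4 covers the complement of $\Omega$ by two sets $E_j$, $j\neq i$, on which Proposition 3.5 applies to $\rho_i,\rho_j$. With $k$ the third index, the Cauchy–Schwarz inequality gives
$$
\int_0^T\!\!\int_{E_j}\sqrt{\rho_1\rho_2\rho_3}\lesssim T^{1/2}\lambda_i^{1-\alpha/2+\nu}[\rho_i][\rho_j]a_k.
$$
If $\lambda_i<\lambda_0$, the same bound holds on all of $\mathbf R^2$, because then $\|\rho_i\|_{L^\infty}\lesssim a_i^2$. Since $\lambda_i\le\lambda_1$ and $a_1\lesssim\lambda_1^{-s}$, we obtain (3.6).

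**Step 2: the numbers $y_Q$ are bounded.** By Proposition 2.3,
$$
y_Q^2\lesssim1+\lambda^{2s}\|S_Q[\theta]\|_{L^1}.
$$
Bernstein's inequality gives $\lambda_1^{1+\alpha}\|\theta^*_{Q_1}\|_{L^\infty}\lesssim\lambda_1^{1/2}$, and so $y_Q^2\lesssim\lambda^{1/2}$. Therefore, for every $N\ge1$,
$$
Y_N=\sup_Q\frac{y_Q^2}{1+\lambda/N}<\infty.
$$

Now apply (3.6) to each term of $S_Q[\theta]$, with $a_2\lesssim\lambda_2^{-s}$ and $a_3\lesssim\lambda^{-s}$. We get
$$
\begin{aligned}
y_Q^2&\lesssim1+T^{1/2}\sum_{\lambda_1\le\lambda_2,\ \lambda_2\gtrsim\lambda}\lambda_1^{-\nu}\Big(\frac\lambda{\lambda_2}\Big)^s\big(y_{Q_1}y_{Q_2}+y_{Q_1}y_Q+y_{Q_2}y_Q\big)\\
&\lesssim1+T^{1/2}Y_N\sum_{\lambda_2\gtrsim\lambda}\Big(\frac\lambda{\lambda_2}\Big)^s\Big(1+\frac{\lambda_2}N\Big)\lesssim1+T^{1/2}Y_N\Big(1+\frac\lambda N\Big).
\end{aligned}
$$
Thus $Y_N\le C+CT^{1/2}Y_N$, with $C$ independent of $N$. For $T$ small this gives $Y_N\le2C$. Letting $N\to\infty$, we find $y_Q\lesssim1$, and the theorem follows from (3.6). ∎

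## 4. Cauchy problem

In this section we prove Theorem 1.2. The time $T_0\gtrsim1$ is decreased when necessary.

### 4.1. A priori estimates

Let $\tilde\zeta$ be a Lipschitz function with values in $[0,1]$, and let $W=1+\lambda^\alpha\tilde\zeta^2$. Then
$$
W(x)\lesssim W(y)\big(1+\lambda^\alpha\min(1,|x-y|^2)\big).
$$
In particular $W(x)\lesssim W(y)$ for $|x-y|\le1/\lambda$. Using also $w_\lambda(z)\lesssim\lambda^{-\alpha}|z|^{-2-\alpha}$ and (2.2), we get
$$
w_\lambda*W\lesssim W,\qquad\big\|W(f_Q^*)^2\big\|_{L^\infty}\lesssim\lambda^2\int W(f_Q^*)^2\simeq\lambda^2\int W|f_Q|^2. \tag{4.1}
$$
If $\tilde\zeta\in C_b^\infty$, we have the standard commutator bound $\sum_Q\lambda^{2s+2}\|[\varphi_Q(D),\tilde\zeta]f\|_{L^2}^2\lesssim\|f\|_{H^s}^2$. It follows that
$$
\|f\|_{s,\tilde\zeta}^2\simeq\sum_Q\lambda^{2s}\int(1+\lambda^\alpha\tilde\zeta^2)(f_Q^*)^2. \tag{4.2}
$$
The constants in (4.1) and (4.2) do not depend on $M$.

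Under Assumption 3.1, choose $L\lesssim1$ such that $|v||\nabla\zeta|\le L$ for all the velocities $v$ of Proposition 2.3(B). Set
$$
W_\lambda(t,x)=1+\lambda^\alpha(\zeta(x)-Lt)_+^2.
$$

**Proposition 4.1.** *Let $\theta$ be a smooth solution satisfying Assumption 3.1 with $T\le T_0$. Let $\varpi>0$ satisfy $2\le\varpi(2\lambda)/\varpi(\lambda)\le2^{s+1}$. Then*
$$
\sum_Q\varpi(\lambda)^2\sup_{t\le T}\int W_\lambda(\theta_Q^*)^2\,dx\le16\sum_Q\varpi(\lambda)^2\int W_\lambda(\theta_Q^*)^2\,dx\Big|_{t=0}.
$$
*The same holds with $W_\lambda$ replaced by $1$.*

*Proof.* With $\rho=(\theta_Q^*)^2$ we have
$$
\partial_t(W_\lambda\rho)+\operatorname{div}(W_\lambda\rho v)=W_\lambda R+(\partial_tW_\lambda+v\cdot\nabla W_\lambda)\rho.
$$
So $W_\lambda\rho$ is a density carried by $\theta$. The last term is nonpositive, by the choice of $L$. Integrating the identity therefore bounds its $L^1$ norm as well as the mass.

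Put $z_Q=[W_\lambda\rho]$ and $b_Q^2=\int W_\lambda\rho\,dx|_{t=0}$. By (2.4) and (4.1),
$$
z_Q^2\le2b_Q^2+C\|W_\lambda S_Q[\theta]\|_{L^1}.
$$
In $S_Q[\theta]$ we have $\lambda\lesssim\lambda_2$, so $W_\lambda\lesssim(W_\lambda W_{\lambda_2})^{1/2}$. Theorem 3.3 then gives
$$
z_Q\le2b_Q+CT^{1/2}\sum_{\lambda_2\gtrsim\lambda}z_{Q_2}.
$$
The last sum defines a bounded operator on $\ell^2$ with weight $\varpi$, uniformly in $\varpi$. The sequence $z$ belongs to this space because $\theta$ is smooth. For $T$ small we absorb the sum. The proof without $W_\lambda$ is identical. ∎

### 4.2. Contraction estimates

**Proposition 4.2.** *Let $\theta^1,\theta^2$ satisfy Assumption 3.1 with the same $g_*$ and with $T\le T_0$. Then*
$$
\sup_{t\le T}\|(\theta^1-\theta^2)(t)\|_{L^2}\lesssim\|(\theta^1-\theta^2)(0)\|_{L^2}.
$$

*Proof.* The difference of the two fluid velocities need not be small compared with the group velocities. We therefore use both of the equations satisfied by $d=\theta^1-\theta^2$:
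$$
\partial_td+U\theta^i\cdot\nabla d+(e+\nabla\theta^{3-i})\cdot Ud=0,\qquad i=1,2.
$$
By Proposition 2.3(A), the function $\rho=(d_Q^*)^2$ is a density carried by $\theta^1$, and also a density carried by $\theta^2$.

Let $x_Q$ be the sum of the two corresponding quantities $[\rho]$. Then
$$
x_Q^2\lesssim\|d_Q(0)\|_{L^2}^2+\sum_{i=1,2}\|S_Q[\theta^i,d]\|_{L^1}.
$$
Bernstein's inequality shows that $x_Q^2\lesssim\lambda^{1/2-s}$, so $\sum x_Q^2<\infty$. Applying Theorem 3.3 to each $\theta^i$, we get
$$
x_Q^2\lesssim\|d_Q(0)\|_{L^2}^2+Tx_Q^2+T^{1/2}\sum_{(Q_1,Q_2,Q)\text{ interacting}}\lambda_1^{-\nu}x_{Q_2}x_Q.
$$
The two largest frequencies of each triple are comparable. Hence, for fixed $Q_2$ and $Q$, the sum of $\lambda_1^{-\nu}$ is $O(\min(\lambda/\lambda_2,\lambda_2/\lambda)^\nu)$. Schur's test gives
$$
\sum_Qx_Q^2\lesssim\|d(0)\|_{L^2}^2+T^{1/2}\sum_Qx_Q^2,
$$
and we conclude for $T$ small. ∎

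### 4.3. Existence and uniqueness

Let $\theta_0\in\mathcal D$ and $g_0=e+\nabla\theta_0$. Since $s>2$, the field $g_0$ is bounded and Hölder continuous, uniformly on $\mathcal D$. Choose $c\le\min(1,c_0/2)$ with $|g_0|\le1/c$, and take $\delta$ as in Section 3. Let $g_*$ be a mollification of $g_0$ with $|g_*-g_0|\le\delta/4$. All constants below are uniform on $\mathcal D$.

**Step 1: smooth solutions.** Let $M_1\ge M_0$. Consider data $\tilde\theta_0\in H^\infty$ such that
$$
\|\tilde\theta_0\|_{s,\zeta}\le M_1,\qquad\|\nabla\tilde\theta_0-\nabla\theta_0\|_{L^\infty}\le\delta/4. \tag{4.3}
$$
Suppose that the smooth solution $\tilde\theta$ satisfies Assumption 3.1 on $[0,T']$, where $T'\le T_0$ and $LT'\le1/4$. Then $W_\lambda\ge\lambda^\alpha/16$ on $\{\zeta\ge1/2\}$.

Proposition 4.1 with $\varpi=\lambda^s$, together with (4.1) and (4.2), gives on $[0,T']$
$$
\|\tilde\theta(t)\|_{s,\zeta_1}+\sup_Q\lambda^{s-1+\alpha/2}\|\tilde\theta_Q^*(t)\|_{L^\infty(\Omega)}\le C_2M_1, \tag{4.4}
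$$
where $C_2$ does not depend on $M$. At $t=0$ this bound follows directly from (4.1) and (4.2). Fix $M\ge\max(1,2C_2M_1,\|\nabla g_*\|_{L^\infty})$. Then (a) and (b) hold with $M/2$ in place of $M$.

The equation gives $\|\tilde\theta(t)-\tilde\theta_0\|_{L^2}\lesssim t$. By interpolation with (a), condition (c) holds with $3\delta/4$ in place of $\delta$, provided that $T'$ is at most a small constant $T\gtrsim1$.

Finally, Proposition 4.1 with $\varpi=\lambda^{s+1}$ bounds $\tilde\theta$ in $H^{s+1}$, and hence bounds $\|\tilde\theta\|_B$. By continuity and Corollary 2.4, the solution $\tilde\theta$ exists on $[0,T]$ and satisfies all these bounds there.

**Step 2: existence.** Let $\theta_0^n=\chi_0(D/n)\theta_0$. The commutators $[\chi_0(D/n),\zeta]$ are uniformly of order $-1$. So $\theta_0^n$ satisfies (4.3) for large $n$, if $M_1$ is a suitable multiple of $M_0$. By Proposition 4.2, the solutions $\theta^n$ converge in $C^0([0,T];L^2)$.

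Choose a nondecreasing sequence $k(\lambda)\to\infty$ with $k(2\lambda)\le2k(\lambda)$ and
$$
\sum_Qk(\lambda)^2\lambda^{2s}\|(\theta_0)_Q\|_{L^2}^2<\infty.
$$
The unweighted form of Proposition 4.1, with $\varpi=\lambda^sk(\lambda)$, shows that the high-frequency tails of $\theta^n$ in $H^s$ are small uniformly in $n$ and $t$. Hence $\theta^n$ converges in $C^0([0,T];H^s)$. The limit solves (1.1) and inherits the bounds of Step 1 and the bound on the tails.

**Step 3: uniqueness.** Let $\theta'$ be another solution with the same data and with $\sup_t\|\theta'\|_{s,\zeta_1}<\infty$. By (4.1) and (4.2), it satisfies (a) and (b) for some $M$.

Suppose that $\theta'(t_0)=\theta(t_0)$. Since $\nabla\theta'$ is continuous in time with values in $L^\infty$, the solution $\theta'$ satisfies (c) for some time after $t_0$. Proposition 4.2 shows that the two solutions agree slightly beyond $t_0$. They therefore agree on $[0,T]$. Together with Step 1, this proves assertions 1 and 3.

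**Step 4: continuity.** Let $\theta_0^n\to\theta_0$ in $H^s$, within $\mathcal D$. For large $n$, the construction of Step 2 can be carried out for $\theta_0^n$ with the same $g_*$. Since a convergent sequence is precompact, one sequence $k(\lambda)$ serves for all $n$, with a uniform bound. Proposition 4.2 and the uniform bound on the tails give convergence in $C^0([0,T];H^s)$.

This completes the proof of Theorem 1.2. ∎

## 5. Norm inflation

In this section $\mu\to\infty$, and the symbols $O$ and $o$ refer to this limit, uniformly in time. We fix a real radial function $\chi\in C_0^\infty(B(0,1))$ with $\chi(0)=1$.

### 5.1. Approximate solutions

**Lemma 5.1.** *Let $\kappa>0$ and $0<t_\mu\le1$. Let $\theta^a\in C^1([0,t_\mu];H^\infty)$ have residual $r$, and assume that*
$$
\int_0^{t_\mu}\|\theta^a\|_B=O(1),\qquad\|\theta^a\|_{H^k}=O(\mu^k)\ \text{ for all }k,\qquad t_\mu\int_0^{t_\mu}\|r\|_{L^2}=O(\mu^{-2-\alpha-\kappa}).
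$$
*For large $\mu$, the smooth solution with initial value $\theta^a(0)$ exists on $[0,t_\mu]$. It equals $\theta^a+d$, where*
$$
t_\mu\|d\|_{H^\sigma}=O(\mu^{\sigma-2-\alpha-\kappa/2})\quad(0\le\sigma\le3).
$$
*In particular,*
$$
t_\mu\big(\|d\|_B+\mu\|d\|_{L^\infty}+\mu\|Ud\|_{L^\infty}\big)=o(1). \tag{5.1}
$$

*Proof.* By (2.10), $t_\mu\|d\|_{L^2}=O(\mu^{-2-\alpha-\kappa})$. As long as $t_\mu\|d\|_B\le1$, estimate (2.9) gives $\|d\|_{H^k}=O(\mu^k)$ for every $k$. Interpolation with $k$ large yields the $H^\sigma$ bounds, and the Sobolev embedding yields (5.1). We conclude by continuity and Corollary 2.4. ∎

### 5.2. Wave packets

Let $\theta$ be a smooth solution on $[0,t_1]$, with flow $X$, and let $x(t)=X(t,x_0)$. Set
$$
D_t=\partial_t+u\cdot\nabla,\qquad Z=g^\perp\cdot\nabla.
$$
The residual of $\theta+p$ is
$$
D_tp-Z|D|^{\alpha-1}p+Up\cdot\nabla p. \tag{5.2}
$$

Near the curve $x(t)$ we use spatial coordinates $y=(y_1,y_2)$ such that $D_ty=0$ and $y(t,x(t))=0$. We consider two situations.

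- **(I)** Here $g(0,x_0)\ne0$. We take $y_2=\Theta-\Theta(0,x_0)$, any complementary coordinate $y_1$, and $\phi_\infty=y_2$. We fix $0<\gamma_1<1-\alpha$ and $0<\gamma_2<1$.
- **(II)** We take $y=X(t,\cdot)^{-1}-x_0$ and $\phi_\infty=\xi_0\cdot y$, where $|\xi_0|=1$. We fix $0<\gamma_1=\gamma_2<1-\alpha$.

Set $\xi(t)=\nabla\phi_\infty(t,x(t))\ne0$ and $\tau=\min(\gamma_1,\gamma_2,1-\gamma_2,1-\alpha-\gamma_1)$.

Let $\mathcal A$ be the class of families of smooth functions $a(t,x)$, supported in $\{|y_j|\le\mu^{-\gamma_j},\ j=1,2\}$, such that
$$
\partial_{y_1}^j\partial_{y_2}^ka=O(\mu^{j\gamma_1+k\gamma_2})\quad\text{for all }j,k.
$$
It contains $a_0=\chi(\mu^{\gamma_1}y_1,\mu^{\gamma_2}y_2)$. In both situations $Z\mathcal A\subset\mu^{\gamma_1}\mathcal A$; in (I) this is because $Zy_2=0$.

**Lemma 5.2.** *There exist a real phase $\phi=\phi_\infty+O(\mu^{\alpha-1})$ in $C^\infty$, equal to $\phi_\infty$ in (I), and amplitudes*
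$$
a\in a_0+\mu^{-\tau}\mathcal A,\qquad b\in|\xi(t)|^{\alpha-1}a_0+\mu^{-\tau}\mathcal A,
$$
*with the following properties. For $0<A=A(\mu)\le1$, put $p=A\operatorname{Re}(e^{i\mu\phi}a)$ and $n=A\mu^{-(\gamma_1+\gamma_2)/2}$. Then:*

1. *$\|p\|_{H^\sigma}=O(n\mu^\sigma)$ for $\sigma\ge0$, $\|p\|_{W^{k,\infty}}=O(A\mu^k)$, and $\|p\|_B=O(A\mu^{1+\alpha})$;*
2. *$Up=A\mu^{\alpha-1}\nabla^\perp\operatorname{Re}(e^{i\mu\phi}b)+O(\mu^{-5})$ in $H^3$;*
3. *the residual of $\theta+p$ is $O(An\mu^{\alpha+\gamma_1}+\mu^{-4})$ in $L^2$.*

*Proof.* Fix an integer $N\ge9/\tau$. Let $P_t$ be the Taylor polynomial of degree $N-1$ of $|\xi|^{\alpha-1}$ at $\xi(t)$.

**Step 1: the eikonal equation.** We solve
$$
D_t\phi=\mu^{\alpha-1}P_t(\nabla\phi)Z\phi,\qquad\phi(0)=\phi_\infty(0).
$$
In (I) the solution is $\phi_\infty$, for which both sides vanish. In (II) the equation depends smoothly on the small parameter $\mu^{\alpha-1}$ and is a linear transport equation when this parameter is zero. The method of characteristics gives $\phi=\phi_\infty+O(\mu^{\alpha-1})$ in $C^\infty$, on a fixed neighbourhood of the curve.

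**Step 2: replacing the multiplier.** The operator
$$
e^{-i\mu\phi}\big(D/\mu-\xi(t)\big)e^{i\mu\phi}=\nabla\phi-\xi(t)+D/\mu\quad\text{maps }\mathcal A\text{ into }\mu^{-\tau}\mathcal A. \tag{5.3}
$$
Indeed, $\nabla\phi-\xi(t)$ is $O(\mu^{-\tau})$ on the supports and has bounded derivatives.

With $\eta=\xi/\mu-\xi(t)$, Taylor's formula gives
$$
\langle\xi\rangle^3|\xi|\,\big||\xi|^{\alpha-1}-\mu^{\alpha-1}P_t(\xi/\mu)\big|\le C\mu^4\big(|\eta|^N+|\eta|^{N+4}\big).
$$
Let $\mathcal P=P_t(\nabla\phi+D/\mu)$. By Plancherel's theorem and (5.3), for $a\in\mathcal A$,
$$
\nabla|D|^{\alpha-1}(e^{i\mu\phi}a)=\mu^{\alpha-1}\nabla(e^{i\mu\phi}\mathcal Pa)+O(\mu^{-5})\quad\text{in }H^3. \tag{5.4}
$$

**Step 3: the transport equations.** By the eikonal equation,
$$
D_t(e^{i\mu\phi}a)-\mu^{\alpha-1}Z(e^{i\mu\phi}\mathcal Pa)=e^{i\mu\phi}(D_ta-\mathcal Ea),
$$
where
$$
\mathcal E=\mu^{\alpha-1}Z\mathcal P+i\mu^\alpha(Z\phi)\big(\mathcal P-P_t(\nabla\phi)\big).
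$$
The second term vanishes in (I). In (II), $\mathcal P-P_t(\nabla\phi)$ maps $\mathcal A$ into $\mu^{\gamma_1-1}\mathcal A$. In both cases $\mathcal E\mathcal A\subset\mu^{\alpha-1+\gamma_1}\mathcal A\subset\mu^{-\tau}\mathcal A$.

In the coordinates $(t,y)$ we have $D_t=\partial_t$. We solve $D_ta_{j+1}=\mathcal Ea_j$ with $a_{j+1}(0)=0$, which gives $a_j\in\mu^{-j\tau}\mathcal A$. Set $a=\sum_{j<N}a_j$ and $b=\mathcal Pa$.

Assertion 1 follows by differentiation and interpolation, and assertion 2 follows from (5.4). The linear part of (5.2) is $O(\mu^{-5})$ in $L^2$.

**Step 4: the quadratic term.** For $a',b'\in\mathcal A$ and any signs,
$$
\nabla^\perp(e^{\pm i\mu\phi}b')\cdot\nabla(e^{\pm i\mu\phi}a')=O(\mu^{1+\gamma_1}).
$$
Indeed, the term in $\mu^2$ vanishes, the field $\nabla^\perp\phi\cdot\nabla$ maps $\mathcal A$ into $\mu^{\gamma_1}\mathcal A$, and $\nabla^\perp b'\cdot\nabla a'=O(\mu^{\gamma_1+\gamma_2})$. The supports have measure $O(\mu^{-\gamma_1-\gamma_2})$, and assertion 3 follows. ∎

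### 5.3. Large deformation of the flow

**Proposition 5.3.** *Let $\theta_0,x_0,s$ be as in Theorem 1.3, and let $0<\eta<1$. There exist $t_1\le\eta$, $x_1\in B(x_0,\eta)$ and $p_0\in C_0^\infty(B(x_0,\eta))$ with $\|p_0\|_{H^s}+\|p_0\|_{W^{1,\infty}}\le\eta$, such that the solution with initial value $\theta_0+p_0$ is smooth on $[0,t_1]$ and its flow satisfies $|\nabla\tilde X(t_1,x_1)|\ge1/\eta$.*

*Proof.* Let $\theta$ be the smooth solution with initial value $\theta_0$. Let $\Gamma$ be a large constant, fixed before $\mu$.

**Case 1: $g(0,x_0)\neq0$.** Fix $t_1\in(0,\eta]$ within the lifespan of $\theta$. We use situation (I), with $A=\Gamma\mu^{-1-\alpha}$. Then $n=\Gamma\mu^{-\sigma}$, where
$$
\sigma=1+\alpha+\frac{\gamma_1+\gamma_2}2.
$$
This number can be made arbitrarily close to $2+\alpha/2$, so we may assume $\sigma>\max(s,2)$. Then $p(0)\to0$ in $H^s\cap W^{1,\infty}$ and $\|p\|_B=O(1)$.

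The residual is $O(\mu^{\gamma_1-1-\sigma}+\mu^{-4})$, and $\gamma_1-1-\sigma<-2-\alpha$. Lemma 5.1 therefore gives an exact solution $\tilde\theta=\theta+p+d$ on $[0,t_1]$.

Since $\|U(p+d)\|_{L^\infty}=O(\mu^{-1})$, we have $\tilde X(t,x_0)=x(t)+O(\mu^{-1})$. Moreover $\Theta+p+d$ is constant along this trajectory, and $\|p+d\|_{L^\infty}=o(\mu^{-1})$. Hence $\mu\phi\to0$ and $a_0\to1$ along it. By Lemma 5.2(2) and (5.1),
$$
\nabla\tilde u(t,\tilde X(t,x_0))\longrightarrow\big(\nabla u-\Gamma|g|^{\alpha-1}g^\perp\otimes g\big)(t,x(t)),
$$
uniformly in $t$, where $(\nabla u)_{ij}=\partial_ju_i$.

Let $F(t)=\nabla X(t,x_0)$ and $\bar g=g(0,x_0)$. Since $\Theta$ is transported and $\det F=1$, we have $F^Tg=\bar g$ and $g^\perp=F\bar g^\perp$ along $x(t)$. The matrix $\bar g^\perp\otimes\bar g$ has square zero. Solving the limiting variational equation, we find
$$
\nabla\tilde X(t_1,x_0)\longrightarrow F(t_1)\Big(I-\Gamma\int_0^{t_1}|g(t,x(t))|^{\alpha-1}dt\;\bar g^\perp\otimes\bar g\Big).
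$$
It suffices to take $x_1=x_0$, then $\Gamma$ large, and then $\mu$ large.

**Case 2: $g(0,x_0)=0$.** Then $g(t,x(t))=0$ for all $t$. Fix $0<\kappa<\min(\alpha,2+\alpha-s)$ and set
$$
p=\mu^{\kappa-1-\alpha}\chi\big(\mu(x-x(t))\big),\qquad t_\mu=\Gamma\mu^{-\kappa}.
$$
Again $p(0)\to0$ in $H^s\cap W^{1,\infty}$, and $\|p\|_B=O(\mu^\kappa)$. As $\chi$ is radial, $Up\cdot\nabla p=0$. The residual of $\theta+p$ is thus
$$
\big(u-u(t,x(t))\big)\cdot\nabla p+g\cdot Up.
$$
Both coefficients are $O(|x-x(t)|)$, and $|z|\,U\chi(z)\in L^2$. So the residual is $O(\mu^{\kappa-2-\alpha})$ in $L^2$, and Lemma 5.1 applies.

In the variables $z=\mu(x-x(t))$ and $t'=\mu^\kappa t\in[0,\Gamma]$, the velocity of the exact solution becomes $\mu^{1-\kappa}(\tilde u-u(t,x(t)))$. By (5.1) it converges to $U\chi$ in $C^1_{\rm loc}$, uniformly in $t'$.

Now $U\chi=\omega(|z|)z^\perp$, where $\omega$ is not identically zero and tends to $0$ at infinity. Pick $z_0\neq0$ with $\omega'(|z_0|)\ne0$. At $z_0$, the differential of the flow of $U\chi$ grows linearly in $t'$. We take $t_1=t_\mu$ and $x_1=x_0+z_0/\mu$, with $\Gamma$ large and then $\mu$ large. ∎

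### 5.4. Proof of Theorem 1.3

Apply Proposition 5.3 with $\eta\le\varepsilon/2$, and fix the resulting smooth solution $\tilde\theta$. We use situation (II) for $\tilde\theta$ at the point $x_1$. Here $\xi(t)=\nabla\tilde X(t,x_1)^{-T}\xi_0$. Since $\det\nabla\tilde X=1$, we can choose $\xi_0$ so that $|\xi(t_1)|\ge1/\eta$.

Take $0<\gamma_1<\min(1-\alpha,s-1-\alpha)$ and $A=\varepsilon'\mu^{\gamma_1-s}$, so that $n=\varepsilon'\mu^{-s}$. Then $\|p\|_B\to0$. The residual is $O(\mu^{2\gamma_1+\alpha-2s}+\mu^{-4})$, and $2\gamma_1+\alpha-2s<-2-\alpha$. By Lemma 5.1, the solution with initial value $\tilde\theta(0)+p(0)$ exists on $[0,t_1]$ and equals $\tilde\theta+p+o(1)$ in $H^s$.

By (5.3), the spectrum of $e^{i\mu\phi}a$ concentrates at $\mu\xi(t)$. The coordinates $y$ preserve area, so
$$
\|p(t)\|_{H^s}\longrightarrow2^{-1/2}\varepsilon'\|\chi\|_{L^2}|\xi(t)|^s.
$$
Choose $\varepsilon'$ so that this limit equals $\varepsilon/4$ at $t=0$. For large $\mu$, the total initial perturbation then has the required size and support.

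Finally, $p(t_1)$ tends to $0$ weakly in $H^s$. Therefore
$$
\liminf_{\mu\to\infty}\|\tilde\theta(t_1)+p(t_1)\|_{H^s}\ge\frac\varepsilon4\,\eta^{-s},
$$
which exceeds $1/\varepsilon$ if $\eta$ was chosen small enough. ∎
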